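# Tight inapproximability of network flow interdiction

Claude

*Autonomous unpublished manuscript*

## Abstract

In network flow interdiction, one deletes at most $k$ edges of a capacitated network so as to minimize the maximum $s$–$t$ flow. The best known approximation ratios are linear: $2(n-1)$ and $O(k)$. We prove that they are essentially optimal. Unless $\mathrm{FPT}=\mathrm{W}[1]$, no polynomial-time algorithm achieves ratio $n^{1-\varepsilon}$ or $k^{1-\varepsilon}$, for any $\varepsilon>0$. The same holds for the value of maximum robust flow, that is, of randomized network interdiction. It also holds for the equilibrium throughput of the Dahan–Amin–Jaillet game once the interdictor has a budget.

The core of the proof is a near-linear gap for the size of the smallest Hall violator in a bipartite graph. The reduction is deterministic and uses no PCP theorem. Its soundness rests on the polynomial method for the joints problem.

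## 1. Introduction

Consider a network with $n$ vertices, $m$ capacitated edges, terminals $s,t$, and a budget $k\le m$. Write $M=n+m$. The *network flow interdiction* problem, which goes back to Wollmer [25], asks for

$$\mathrm{NFI}=\min_{|S|\le k}\ (\text{maximum } s\text{–}t \text{ flow after deleting the edge set } S).$$

If the router must commit to a feasible path flow $x$ without seeing $S$, we get the *maximum robust flow* [1]:

$$\mathrm{RF}=\max_x\ \min_{|S|\le k}\ \sum_{P:\,P\cap S=\emptyset}x_P .$$

By the minimax theorem, RF is also the value of the game in which the interdictor randomizes [2]. Clearly $\mathrm{RF}\le \mathrm{NFI}$.

Dahan, Amin and Jaillet [9] replaced the budget by prices. Their router receives $p_1$ per unit of surviving flow and pays linear transportation costs. Their interdictor receives $p_2$ per unit of destroyed flow and pays for each deleted edge. They computed equilibria of this simultaneous game in polynomial time on acyclic networks, and Matuschke [19] extended this to much more general systems. By the *budgeted game* we mean their game with the added restriction $|S|\le k$. Its *equilibrium throughput* is the expected surviving flow in a Nash equilibrium. We ask how much of the tractability survives the budget, even approximately.

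### Previous results

**Algorithms.** Chestnut and Zenklusen [6] gave a $2(n-1)$-approximation for undirected NFI, which also handles arbitrary deletion costs. Ratio $O(k)$ is known for NFI [2, 8]. For RF, Bertsimas, Nasrabadi and Orlin [2] obtained ratio $1+\lfloor k/2\rfloor\lceil k/2\rceil/(k+1)$. Burch et al. [4] obtain ratio $1+1/\delta$ for NFI if the budget may be exceeded by a factor $1+\delta$.

**Hardness.** NFI is strongly NP-hard [22, 26]. So is RF [10], which remains NP-hard for each fixed $k\ge2$ [20]. I know of no earlier superconstant inapproximability result for RF.

The strongest known inapproximability of NFI is inherited from Densest $k$-Subgraph and its hypergraph variants [6, 13]:

- With Manurangsi's theorem [18], it excludes ratio $n^{1/(\log\log n)^{O(1)}}$ under the Exponential Time Hypothesis (ETH), and ratio $n^{o(1)}$ under Gap-ETH.
- Fixed polynomial factors, with small exponents, follow from average-case conjectures such as Dense versus Random [7].
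- Recent preprints [21, 24] give NP-hardness of Densest $k$-Subgraph within some constant factor close to 1.

Densest $k$-Subgraph has an $n^{1/4+\varepsilon}$-approximation [3], so the reduction of [6] cannot give a near-linear bound.

### New results

Approximating a quantity $v$ within $\rho$ means returning a number in $[v,\rho v]$. The hypothesis $\mathrm{FPT}\ne\mathrm{W}[1]$ says that $\kappa$-Clique has no algorithm running in time $f(\kappa)|G|^{O(1)}$ with $f$ computable. It is implied by ETH.

**Theorem 1.** *Assume $\mathrm{FPT}\ne\mathrm{W}[1]$ and fix $\varepsilon>0$. No polynomial-time algorithm approximates any of the following within $M^{1-\varepsilon}$:*

1. *NFI, either in simple undirected graphs or in acyclic digraphs;*
2. *RF, in acyclic digraphs;*
3. *the equilibrium throughput of the budgeted game.*

*In particular, ratios $n^{1-\varepsilon}$ and $k^{1-\varepsilon}$ are impossible. The instances use only two capacities, both polynomially bounded. In the directed instances, every path has at most three arcs.*

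Thus the known algorithms for NFI and RF have the optimal exponent. The assumption is weaker than those behind the earlier subpolynomial bounds.

Let $\Gamma=(L,R,E)$ be a bipartite graph and write $\|\Gamma\|=|L|+|R|+|E|$. A *violator* is a set $X\subseteq L$ with $|N(X)|<|X|$. Let $g(\Gamma)$ be the least size of a violator, or $\infty$ if there is none. This is the girth of the transversal matroid of $\Gamma$. Computing it exactly is W[1]-hard [12]. Theorem 1 follows from the next result, which shows that it is also hard to approximate within $\|\Gamma\|^{1-\varepsilon}$.

**Theorem 2.** *Fix an integer $c\ge5$. Given a graph $G$ and an integer $\kappa$, one can construct, in deterministic time $2^{O(\kappa^7)}|G|^{O(1)}$, an integer $Q\ge12$ and a bipartite graph $\Gamma$ with $\|\Gamma\|\le Q^{c+2}$ such that:*

- *if $G$ has a $\kappa$-clique, then $g(\Gamma)\le Q^2$;*
- *otherwise, $g(\Gamma)\ge Q^{c-2}$.*

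*The implied constants depend only on $c$.*

Section 5 gives a separate, weaker bound aimed at the assumption $\mathrm P\ne\mathrm{NP}$. It shows that NP-hardness of Densest $k$-Subgraph within *some* constant implies NP-hardness of all these problems within *every* constant.

### Idea of the proof

A theorem of Lin provides a graph whose suitably dense subgraphs can use just $\sigma$ left vertices in the yes case, but must use many more in the no case. This gap depends only on $\kappa$. We move it into the exponent.

Place a copy of the graph at every point of $\mathbb F_q^{c\sigma}$, and give each left vertex a direction in this space. Hall's condition is arranged to force two things on a minimal violator. At each point it occupies, it contains a dense subgraph. Each edge of that subgraph then recurs many times along the line in the direction of its left endpoint.

In the yes case, a $\sigma$-dimensional subspace supports a violator. In the no case, every occupied point lies on rich lines in $(c-1)\sigma$ independent directions. The polynomial method then shows that nearly $q^{(c-1)\sigma}$ points are occupied. The space needs to be only polynomially larger than the input, which makes the reduction efficient.

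## 2. Three ingredients

The first ingredient is the only substantial result that we use without proof. We quote it in the form given in [5, Section 2].

**Theorem 3 (Lin [16]).** *There is a polynomial-time algorithm with the following property. It takes a $\nu$-vertex graph $G$ and an integer $\kappa$ with $6\mid\kappa+1$ and $\lceil\nu^{6/(\kappa+6)}\rceil>(\kappa+6)!$. It outputs a bipartite graph $(A,B,F)$ such that, for $\sigma=\binom{\kappa}{2}$:*

- *if $G$ has a $\kappa$-clique, some $\sigma$ vertices of $A$ have at least $\nu^{6/(\kappa+1)}$ common neighbors;*
- *otherwise, any $\sigma$ vertices of $A$ have at most $(\kappa+1)!$ common neighbors.*

The second is the subspace-evasive set of Dvir and Lovett [11]. We include a proof of the version we need.

**Lemma 4.** *Let $1\le r<D<q$ with $q$ prime. In time $q^{O(D)}$ one can construct a set $\Phi\subseteq\mathbb F_q^D$ of size at least $q^{D-r}$ that meets every linear subspace of dimension at most $r$ in at most $D^r$ points.*

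*Proof.* Put $d_j=D+1-j$ and define $f:\mathbb F_q^D\to\mathbb F_q^r$ by

$$f_i(x)=\sum_{j=1}^D j^{\,i-1}x_j^{d_j}\qquad(1\le i\le r).$$

Let $\Phi$ be a largest fiber of $f$. It has at least $q^{D-r}$ points and can be found by enumeration.

It suffices to consider a subspace $H$ of dimension exactly $r$. Take a basis of $H$ in reduced row echelon form, and let $J$ be its set of pivot columns. On $H$, each coordinate $x_{j'}$ with $j'\notin J$ is a linear combination of the pivot coordinates $x_j$ with $j<j'$.

The Vandermonde matrix $(j^{i-1})_{i\le r,\,j\in J}$ is invertible. So on $\Phi\cap H$ we have identities

$$x_j^{d_j}=\gamma_j+\sum_{j'\notin J}\gamma_{jj'}\,x_{j'}^{d_{j'}}\qquad(j\in J),\tag{1}$$

with constant coefficients.

Give the pivot variable $x_j$ weight $1/d_j$, so the left side of (1) has weight 1. Expand the right side in the pivot variables. A monomial arising from $x_{j'}^{d_{j'}}$ has $d_{j'}$ factors, each of weight less than $1/d_{j'}$. Hence every monomial on the right has weight less than 1.

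Repeated use of (1) therefore terminates. It expresses every polynomial in the pivot variables, as a function on $\Phi\cap H$, through monomials in which each $x_j$ has exponent less than $d_j$. Every function on $\Phi\cap H$ is such a polynomial, because the pivot coordinates determine the point. Comparing dimensions gives $|\Phi\cap H|\le\prod_{j\in J}d_j\le D^r$. ∎

The third is the standard joints argument [14, 15, 23], preceded by a generic projection.

**Lemma 5.** *Let $q$ be prime, let $r,w\ge1$ be integers, and let $P\subseteq\mathbb F_q^D$ be nonempty. Suppose every point of $P$ lies on $r$ lines with linearly independent directions, each containing more than $w$ points of $P$. Then $|P|\ge\binom{w+r}{r}$.*

*Proof.* Fix $r$ such lines at each point. Let $\mathbb K$ be the algebraic closure of $\mathbb F_q$. Choose a linear map $\pi:\mathbb K^D\to\mathbb K^r$ that sends the $r$ directions at each point to a basis. Such a map exists, since we only need finitely many nonzero polynomials in the entries of $\pi$ not to vanish, and $\mathbb K$ is infinite.

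Suppose $|P|<\binom{w+r}{r}$. Then some nonzero polynomial in $r$ variables, of degree at most $w$, vanishes on $\pi(P)$. Let $\psi$ be one of least degree. It is not constant.

Let $x\in P$ and let $v$ be one of its chosen directions. The univariate polynomial $z\mapsto\psi(\pi x+z\pi v)$ has degree at most $w$ and more than $w$ roots, so it is zero. Hence $\nabla\psi(\pi x)\cdot\pi v=0$. The vectors $\pi v$ form a basis, so $\nabla\psi(\pi x)=0$.

Thus every partial derivative of $\psi$ vanishes on $\pi(P)$. By minimality of the degree, they are all the zero polynomial. So every exponent in $\psi$ is divisible by $q$. Since $\mathbb K$ is perfect, $\psi=\psi_1^q$ for some polynomial $\psi_1$. But $\psi_1$ vanishes on $\pi(P)$ and has smaller degree, a contradiction. ∎

## 3. Proof of Theorem 2

### Parameters

By adding at most five universal vertices to $G$ and increasing $\kappa$ accordingly, we may assume $6\mid\kappa+1$. Set

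$$\sigma=\binom\kappa2\ge10,\qquad \ell=(\kappa+1)!,\qquad D=c\sigma,\qquad r=(c-1)\sigma,$$

$$K=D^r,\qquad \alpha=\ell K^\sigma,\qquad h=2\sigma\alpha+1 .$$

Add isolated vertices to $G$ until its order $\nu$ satisfies $\nu^{6/(\kappa+6)}>\max\{h,(\kappa+6)!\}$. Theorem 3 gives a bipartite graph $(A,B,F)$. In the yes case, some $\sigma$ vertices of $A$ have at least $h$ common neighbors. In the no case, any $\sigma$ vertices of $A$ have at most $\ell$.

Let $q$ be the least prime with

$$q\ge q_0:=\max\{\sigma h,\ (2\sigma r)^c\}\qquad\text{and}\qquad q^\sigma>|A|+|F|.$$

Put

$$Q=q^\sigma,\qquad w=\lfloor q/(2\sigma)\rfloor\ge1 .$$

We have $q>D$ and $q^{D-r}=Q>|A|$. So Lemma 4 provides a set $\Phi$ and an injection $\varphi:A\to\Phi\setminus\{0\}$.

### Construction

The left side of $\Gamma$ is $L=F\times\mathbb F_q^D$. The right side is a disjoint union of *blocks*, and the vertices in a block all have the same neighbors. There are three kinds of block.

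| Block | Index set | Size |
|---|---|---|
| $[a,x]$ | $a\in A$, $x\in\mathbb F_q^D$ | $\alpha$ |
| $[b,x]$ | $b\in B$, $x\in\mathbb F_q^D$ | $\sigma-1$ |
| $[e,\Lambda]$ | $e=(a,b)\in F$, $\Lambda$ a line with direction $\varphi(a)$ | $w$ |

For $e=(a,b)$, the left vertex $(e,x)$ is adjacent to all vertices of exactly three blocks:

$$[a,x],\qquad [b,x],\qquad [e,\ x+\mathbb F_q\varphi(a)].$$

Isolated right vertices are discarded.

### Size and running time

We have $|L|=|F|\,Q^c\le Q^{c+1}$. Each left vertex has degree $\alpha+\sigma-1+w\le q$. Hence

$$\|\Gamma\|\le3q|L|\le Q^{c+2}.$$

Both $h$ and $q_0$ are at most $2^{O(\kappa^4\log\kappa)}$. By Bertrand's postulate,

$$Q\le(4q_0)^\sigma(|A|+|F|+1)\le2^{O(\kappa^7)}|G|^{O(1)}.$$

Given $(A,B,F)$, the construction takes time $Q^{O(c)}$, as required.

### The yes case

Take $A_0\times B_0\subseteq F$ with $|A_0|=\sigma$ and $|B_0|=h$. Let $U$ be the span of $\varphi(A_0)$, and put

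$$X=(A_0\times B_0)\times U.$$

Then $|X|=\sigma h|U|\le qQ\le Q^2$.

For each $a\in A_0$, the space $U$ is a disjoint union of $|U|/q$ lines with direction $\varphi(a)$. Counting the three kinds of block gives

$$|N(X)|=|U|\Big(\sigma\alpha+(\sigma-1)h+\frac{\sigma hw}{q}\Big).$$

Since $\sigma\alpha<h/2$ and $\sigma hw/q\le h/2$, this is less than $\sigma h|U|$. So $X$ is a violator.

### The no case

If there is no violator, we are done. Otherwise, let $X$ be a smallest one.

**Step 1: a block of size $\omega$ that has a neighbor in $X$ has more than $\omega$ neighbors in $X$.** If not, remove those neighbors from $X$ to obtain a smaller set $X'$. Then

$$|N(X')|\le|N(X)|-\omega<|X|-\omega\le|X'|,$$

so $X'$ is a violator, a contradiction.

Let $P=\{x:(e,x)\in X\text{ for some }e\}$. For $x\in P$, let $F_x=\{e:(e,x)\in X\}$. Let $A_x\subseteq A$ and $B_x\subseteq B$ be the sets of endpoints of $F_x$.

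**Step 2: $|A_x|>K$ for every $x\in P$.** Step 1, applied to $[a,x]$ for any $a\in A_x$, gives $|B_x|>\alpha$. Applied to $[b,x]$, it shows that each $b\in B_x$ has at least $\sigma$ neighbors in $A_x$. Each $\sigma$-subset of $A_x$ has at most $\ell$ common neighbors. Counting as in [5], we get

$$\ell K^\sigma=\alpha<|B_x|\le\ell\binom{|A_x|}{\sigma}\le\ell|A_x|^\sigma .$$

**Step 3: $P$ satisfies the hypothesis of Lemma 5.** Fix $x\in P$. The set $\varphi(A_x)$ consists of more than $D^r$ points of $\Phi$. By Lemma 4, it contains $r$ linearly independent vectors.

For each $a\in A_x$, choose an edge $e=(a,b)\in F_x$, and let $\Lambda=x+\mathbb F_q\varphi(a)$. By Step 1, the block $[e,\Lambda]$ has more than $w$ neighbors in $X$. These have the form $(e,x')$ for distinct points $x'\in\Lambda$. So $\Lambda$ contains more than $w$ points of $P$.

Lemma 5 now gives

$$|X|\ge|P|\ge\binom{w+r}{r}\ge\Big(\frac{w+r}{r}\Big)^r\ge\Big(\frac{q}{2\sigma r}\Big)^r\ge q^{r-\sigma}=Q^{c-2}.$$

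The last inequality uses $(2\sigma r)^r\le q^{r/c}\le q^\sigma$. This proves Theorem 2. ∎

## 4. From violators to networks

Throughout this section, $\Gamma=(L,R,E)$ has a violator and no isolated right vertices. Write $g=g(\Gamma)\le|L|$. Every violator $X$ satisfies

$$|N(X)|+1\ge g,\tag{2}$$

because any $|N(X)|+1$ of its elements form a violator.

Call an edge *light* if its capacity is 1 and *heavy* if its capacity is $C=|L|(|E|+1)$.

**Lemma 6.** *One can construct in polynomial time an acyclic network with $M\le12\|\Gamma\|$ and $\mathrm{RF}=\mathrm{NFI}=g$.*

*Proof.* The vertex set is $\{s,t\}\cup L\cup R$. The arcs are:

- a light arc $(s,u)$ and a heavy arc $(u,t)$ for each $u\in L$;
- a heavy arc $(s,v)$ for each $v\in R$;
- a heavy arc $(v,u)$ for each edge $uv\in E$, where $u\in L$ and $v\in R$.

The budget is $k=|L|-1$.

*Upper bound.* Let $X^*$ be a smallest violator, and delete

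$$S^*=\{(s,v):v\in N(X^*)\}\cup\{(u,t):u\notin X^*\}.$$

Then $|S^*|\le k$. The only surviving paths are $s\to u\to t$ with $u\in X^*$. So $\mathrm{NFI}\le g$.

*Lower bound.* Let $x^*$ send one unit along each path $s\to u\to t$ and $|L|$ units along each path $s\to v\to u\to t$. This flow is feasible.

Let $|S|\le k$. Let $X$ be the set of vertices of $L$ incident with no arc of $S$, and let $Y=\{v\in R:(s,v)\in S\}$. Each arc meets at most one vertex of $L$, and the arcs $(s,v)$ with $v\in R$ meet none. Hence

$$|L|-|X|+|Y|\le|S|\le|L|-1,$$

so $|Y|<|X|$. If $N(X)\not\subseteq Y$, then a path carrying $|L|\ge g$ units survives. Otherwise $X$ is a violator, and $|X|\ge g$ unit paths survive. Thus $g\le\mathrm{RF}\le\mathrm{NFI}\le g$. ∎

**Lemma 7.** *One can construct in polynomial time a simple undirected network with $M\le12\|\Gamma\|$ and $\mathrm{NFI}=g$.*

*Proof.* We first allow parallel edges. Degrees refer to $\Gamma$. On the vertex set $\{s,t\}\cup L\cup R$, take:

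- the edges of $E$, all heavy;
- for each $u\in L$, one light edge $su$, $\deg(u)$ heavy edges $su$, and one heavy edge $ut$;
- for each $v\in R$, one heavy edge $sv$ and $\deg(v)$ heavy edges $vt$.

The budget is $k=|L|+|E|-1$.

Consider the cut whose sink side is $\{t\}\cup X\cup Y$, where $X\subseteq L$ and $Y\subseteq R$. Write $\deg(X)$ for the sum of the degrees in $X$, and $e(X,Y)$ for the number of edges of $E$ between $X$ and $Y$. The cut has $|X|$ light edges. Its number of heavy edges is

$$\big(\deg(X)+\deg(Y)-2e(X,Y)\big)+\big(\deg(X)+|L|-|X|\big)+\big(|Y|+|E|-\deg(Y)\big).$$

This equals $k+1-|X|+z$, where

$$z=|Y|+2e(X,R\setminus Y)\ge|N(X)|.$$

So the cut has $k+1+z$ edges in total.

If $X$ is a smallest violator and $Y=N(X)$, then $z<|X|$. We can then delete all heavy edges of the cut, which gives $\mathrm{NFI}\le g$.

Conversely, delete any $k$ or fewer edges and consider any cut. If one of its heavy edges survives, its remaining capacity is at least $C\ge g$. Otherwise it had at most $k$ heavy edges, so $|N(X)|\le z<|X|$ and $X$ is a violator. At least $z+1$ edges of the cut survive, and $z+1\ge g$ by (2). So $\mathrm{NFI}\ge g$.

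Finally, subdivide every edge into two edges of the same capacity. This makes the graph simple and does not change NFI. The result has at most $6\|\Gamma\|$ edges and at most $6\|\Gamma\|$ vertices. ∎

**Lemma 8.** *The network of Lemma 6 can be given positive transportation and interdiction costs so that every Nash equilibrium of the budgeted game has throughput within $1/4$ of $g$.*

*Proof.* Take $p_1=p_2=1$. Let every arc have unit transportation cost $\eta$ and interdiction cost $\eta$, where $\eta=1/(12|L|C)$. Every flow has value at most $|L|C$, and every path has at most three arcs. So each player's total cost always lies in $[0,1/4]$.

Let $T$ be the throughput of an equilibrium. By deviating to $x^*$, the router gets payoff at least $g-1/4$. Hence $T\ge g-1/4$.

Let $V$ be the expected amount of flow sent. The interdictor's equilibrium payoff is at most $V-T$. Deviating to $S^*$ gives at least $V-g-1/4$. Hence $T\le g+1/4$. ∎

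**Proof of Theorem 1.** We may assume $\varepsilon<1$. Fix $c\ge5$ with $\varepsilon(c+3)>8$. Given $(G,\kappa)$, construct $Q$ and $\Gamma$ by Theorem 2. Test by bipartite matching whether $\Gamma$ has a violator. If it has none, then $G$ has no $\kappa$-clique.

Otherwise, apply Lemma 6, 7 or 8. The resulting instance has $M\le12Q^{c+2}\le Q^{c+3}$. Its value is at most $Q^2+1/4$ in the yes case and at least $Q^{c-2}-1/4$ in the no case. The ratio of these thresholds is at least

$$Q^{c-5}>Q^{(c+3)(1-\varepsilon)}\ge M^{1-\varepsilon}.$$

A polynomial-time $M^{1-\varepsilon}$-approximation would therefore decide $\kappa$-Clique in time $2^{O(\kappa^7)}|G|^{O(1)}$. ∎

### Further consequences

**Finding strategies.** It is equally hard to find an approximately optimal deletion set, since a maximum flow computation evaluates it. The same holds for an explicitly listed mixed interdiction strategy in the RF game. The networks of Lemma 6 have polynomially many paths, so a linear program evaluates such a strategy.

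**Other cut problems.** In the multigraph of Lemma 7, the least number of light edges in a cut with at most $k$ heavy edges is exactly $g$. So Theorem 1 also holds for Budgeted Minimum $s$–$t$ Cut [6]. It holds as well for the single-pair $k$-route cut problem [8, 13], which is equivalent to NFI [17].

**Running time.** Three-coloring a $z$-vertex graph reduces to $\kappa$-Clique on at most $\kappa3^{\lceil z/\kappa\rceil}$ vertices: split the graph into $\kappa$ parts and list their proper colorings. Taking $\kappa=\lceil z^{1/8}\rceil$ gives $M\le2^{O(z^{7/8})}$. So under ETH, Theorem 1 holds even for running time $M^{o((\log M)^{1/7})}$.

## 5. Amplifying a constant NP-hardness gap

This section is independent of Sections 2 and 3. It uses the following premise.

> **(H)** For some $\delta\in(0,1)$, the following is NP-hard. Given a graph $H$ and integers $2\le\kappa\le|V(H)|$ and $\mu\ge1$, distinguish whether some $\kappa$ vertices span at least $\mu$ edges, or any $\kappa$ vertices span at most $(1-\delta)\mu$ edges.

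Rashkovits [24] derives (H) from intermediate results of the preprint [21]. I have not verified those proofs, so I keep (H) as an explicit hypothesis.

**Theorem 9.** *Assume (H). Then $g(\Gamma)$ and all the quantities in Theorem 1 are NP-hard to approximate within every constant factor. For every $\varepsilon>0$, the quantities in Theorem 1 have no polynomial-time $2^{(\log M)^{1-\varepsilon}}$-approximation unless NP has quasi-polynomial-time algorithms.*

The *product* of two bipartite graphs has left side $L_1\times L_2$ and right side $R_1\times R_2$. Two pairs are adjacent when they are adjacent in both coordinates.

**Lemma 10.** *Let $0<\beta\le1$. Suppose that, for $i=1,2$, every $X\subseteq L_i$ satisfies $|N_i(X)|\ge a_i|X|^\beta$. Then every left set $X$ in the product satisfies $|N(X)|\ge a_1a_2|X|^\beta$.*

*Proof.* For $b\in L_2$, let $X_b=\{a:(a,b)\in X\}$ and $f(b)=|N_1(X_b)|$. Thus $f(b)\ge a_1|X_b|^\beta$. For $j\ge1$, let $Y_j=\{b:f(b)\ge j\}$.

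If $v\in N_2(Y_j)$, then at least $j$ elements of $N(X)$ have second coordinate $v$. Together with Minkowski's inequality, this gives

$$|N(X)|\ge\sum_j|N_2(Y_j)|\ge a_2\sum_j\|\mathbf 1_{Y_j}\|_{1/\beta}\ge a_2\|f\|_{1/\beta}\ge a_1a_2|X|^\beta.\qquad∎$$

**Proof of Theorem 9.** Take an instance of (H), and set

$$r=\lceil36/\delta\rceil,\qquad\beta=\frac{r+1}{2r},\qquad\lambda=e^{\delta/(8r)},\qquad p=\mu\kappa^r,\qquad u=2\kappa p .$$

*The base graph.* Its left side is $E(H)\times V(H)^r$. Each left vertex has $\kappa$ private neighbors. In addition, each vertex $v$ of $H$ contributes $p$ right vertices. These are adjacent to the tuples in which $v$ occurs, either as an endpoint of the edge or as one of the other entries.

Let $X$ be a nonempty left set, and let $S$ be the set of vertices of $H$ that occur in it. With $x=|X|/p$ and $y=|S|/\kappa$, we have

$$|N(X)|=u\,(x+y)/2 .$$

In the yes case, some $X$ has $|X|=p$ and $|N(X)|\le u$. We claim that in the no case every $X$ satisfies

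$$|N(X)|\ge\lambda u\,(|X|/p)^\beta.\tag{3}$$

If $y\le1$, then $S$ spans at most $(1-\delta)\mu$ edges. If $y>1$, averaging over the $\kappa$-subsets of $S$ shows that it spans at most

$$(1-\delta)\mu\,\frac{y(y\kappa-1)}{\kappa-1}\le(1-\delta)\mu y^3$$

edges. In both cases, $x\le(1-\delta)\max\{y^r,y^{r+3}\}$. Writing $z=\ln x$, we obtain

$$\ln y\ge\min\Big\{\frac{z+\delta}{r},\frac{z+\delta}{r+3}\Big\}\ge\frac zr-\frac{3|z|}{r^2}+\frac{\delta}{2r}.$$

There are three cases.

- If $|z|\le3$, then $3|z|/r^2\le\delta/(4r)$. So $(x+y)/2\ge\sqrt{xy}\ge\lambda x^\beta$.
- If $z>3$, then $x/2\ge(e/2)x^\beta$, since $1-\beta\ge1/3$.
- If $z<-3$, then $y/2\ge(e/2)x^\beta$, since $\beta-1/r-3/r^2\ge1/3$.

As $e/2\ge\lambda$, this proves (3).

*Amplification.* Take the $\tau$-th power of the base graph, where $\lambda^\tau\ge2$. Replace each left vertex by $2u^\tau$ copies and each right vertex by $p^\tau$ copies. Call the result $\Gamma$. Its size is $|V(H)|^{O(\tau)}$.

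In the yes case, $\Gamma$ has a left set of size $2(up)^\tau$ with at most $(up)^\tau$ neighbors. So $g(\Gamma)\le2(up)^\tau$.

In the no case, let $Z$ be a violator of $\Gamma$. Let $X$ be the set of vertices of the power graph that have a copy in $Z$, and put $\xi=|X|/p^\tau$. By (3) and Lemma 10,

$$2\xi(up)^\tau\ge|Z|>|N(Z)|\ge\lambda^\tau\xi^\beta(up)^\tau .$$

Hence $\xi^{1-\beta}>1$, so $\xi>1$ and $|Z|>\lambda^\tau(up)^\tau$.

The gap is therefore $\lambda^\tau/2$, and Section 4 transfers it to networks as before. Constant $\tau$ gives the first assertion. For the second, take $\tau=\lceil(\log|V(H)|)^{1/\varepsilon}\rceil$. The reduction then runs in quasi-polynomial time and $\log M=O(\tau^{1+\varepsilon})$. So the gap exceeds $2^{(\log M)^{1-\varepsilon}}$ on all large inputs. ∎

The power graph, before copying, gives the same conclusions for Minimum $k$-Union [7]. Some $p^\tau$ left vertices have at most $u^\tau$ neighbors in the yes case, while any $p^\tau$ have at least $\lambda^\tau u^\tau$ in the no case.

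## 6. Open questions

Theorem 1 determines the polynomial-time approximation exponent of NFI and RF. It leaves three questions open.

1. Does the near-linear bound follow from $\mathrm P\ne\mathrm{NP}$ alone?
2. How well can RF be approximated when $k$ is fixed? Here $k$ is part of the input.
3. How hard is it to output a near-optimal robust flow without estimating its value? Our bound concerns the value and the interdictor's strategy. In our instances, the router's optimal flow $x^*$ is explicit.
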